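\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\SP}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\title[$R$-equivalence over strictly Henselian fields]
{$R$-equivalence on homogeneous spaces and conic bundles over strictly Henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

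\begin{abstract}
Over the maximal unramified extension of a $p$-adic field, we prove that $R$-equivalence is trivial on every homogeneous space of a connected linear group and on every conic bundle over the line. This answers a question of Colliot-Th\'el\`ene for these varieties and fields, with no restriction on the stabilizer, the singular fibers, or the prime $p$. The proof constructs self-maps of the line that have two prescribed rational values and whose fibers over a given finite set have large residue fields.
\end{abstract}

\maketitle

\section{Statement of results} \label{sec-intro}

\mni
Let $K$ be a field of characteristic $0$ which is Henselian for a discrete valuation. Assume that its residue field $k$ is algebraically closed, of characteristic $p\geq 0$. The main example is the maximal unramified extension of a finite extension of $\QQ_p$. Varieties are quasi-projective and geometrically integral.

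\begin{notat}
Denote by $\OO$ the valuation ring, by $\pi$ a uniformizer, by $\Kb$ an algebraic closure with absolute value $|\cdot|$, and by $\Gamma$ the group $\Gal(\Kb/K)$. Denote by $\Lambda$ the semilocal ring of $\PP^1_K$ at $\{0,\infty\}$.
\end{notat}

\begin{defn}
Two $K$-points of a variety $V$ are \emph{linked} if they are the values at $0$ and $\infty$ of an element of $V(\Lambda)$. For a linear algebraic $K$-group $H$, two elements of $H^1(K,H)$ are \emph{linked} if they are the fibers at $0$ and $\infty$ of an $H$-torsor over $\Lambda$. In both cases, \emph{$R$-equivalence} is the equivalence relation generated by linking. The variety $V$ is \emph{$R$-trivial} if $V(K)$ consists of exactly one class.
\end{defn}

\mni
By a theorem of Lang, $K$ is a $C_1$ field. Colliot-Th\'el\`ene has asked whether a smooth, projective, rationally connected variety over a $C_1$ field has at most one $R$-equivalence class, cf.\ \cite[\S 10]{CT11}. We answer this over $K$ for two classical families.

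\begin{thm} \label{thm-hom}
\leavevmode
\begin{enumerate}
\item[(i)] For every linear algebraic $K$-group $H$, and in particular for every finite $K$-group scheme, all elements of $H^1(K,H)$ are $R$-equivalent.
\item[(ii)] Every homogeneous space $V$ of a connected linear algebraic $K$-group is $R$-trivial. So is every smooth, projective variety birational to $V$.
\end{enumerate}
\end{thm}

\begin{rmk}
For connected stabilizers, (ii) follows at once from Steinberg's theorem and the theory of tori in \cite{CTSa}. The difficulty lies in the finite groups. Over local fields, $R$-equivalence of torsors under a constant finite group of order prime to $p$ was shown to be trivial by Gille \cite{Gille}, and his theorem was generalized by Moret-Bailly \cite{MB}. In Theorem~\ref{thm-hom} the group need not be constant or solvable, and both the group and the torsors may be wildly ramified.
\end{rmk}

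\begin{thm} \label{thm-fib}
Let $Y$ be a smooth, projective, rationally connected, $R$-trivial $K$-variety. Let $X$ be a smooth, projective $K$-variety with a dominant rational map to $Y$. Assume that the generic fiber is birational to either
\begin{enumerate}
\item[(a)] the twist of $Z$ by a $G$-torsor over $K(Y)$, where $Z$ is a homogeneous space of a connected linear algebraic $K$-group $G$, or
\item[(b)] a smooth quadric of positive dimension.
\end{enumerate}
Then $X$ is rationally connected and $R$-trivial. In particular, every smooth conic bundle over $\PP^n_K$ is $R$-trivial.
\end{thm}

\begin{rmk}
Case (a) includes all Severi--Brauer fibrations, and all equations $N_{L/K}(z)=P(y)$ with $L/K$ finite and $P\neq 0$. For conic bundles over $\PP^1$ with at most five singular geometric fibers, the result is due to Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk}. Over quasi-finite fields, which include $K$ only when $p=0$, Boughattas \cite{Bou} allows more singular fibers under restrictions on their degrees. For conic bundle surfaces over $K$, the triviality of \emph{rational} equivalence is known \cite{CT83}. Over other fields, however, $R$-equivalence on a conic bundle with eight singular fibers can be strictly finer than rational equivalence \cite{UT}.
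\end{rmk}

\mni
Both theorems rest on the following statement about the projective line.

\begin{prop} \label{prop-cover}
Let $\Theta\subset \Kb^\times$ be a finite set, and let $M/K$ be a finite Galois extension. There exists $\phi\in K(u)$ with $\phi(0)=0$ and $\phi(\infty)=\infty$ such that $M\subset K(a)$ for every $a\in\Kb$ with $\phi(a)\in\Theta$.
\end{prop}

\begin{rmk}
\textbf{(i)} Splitting a Brauer class by a self-map of the line is the method by which Yanchevski\u{\i} proved unirationality of conic bundles over Henselian fields \cite{Yan}; see also \cite{Bou}. Unirationality requires no control of the values of $\phi$. For $R$-equivalence, $\phi(\PP^1(K))$ must contain two given points.

\mni
\textbf{(ii)} We first construct $\phi$ on an open disc, by lifting a power series from characteristic $p$ with the help of a theorem of Fargues and Fontaine. We then extend it to $\PP^1$ by attaching teeth outside the disc. This is the comb technique of \cite{KMM}, in the local-global form of \cite[Theorem 1.6]{RS}, with Galois conjugate teeth as in \cite{Kol99}. In our case the smoothed comb is given by a formula.
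\end{rmk}

\mni
Call a smooth, projective variety over a field $F$ of characteristic $0$ a \emph{tower} if it is obtained from $\SP F$ by finitely many steps of type (a) or (b), with $F$ in place of $K$. Smooth projective models of homogeneous spaces and of conic bundles over $\PP^n$ are towers.

\begin{cor} \label{cor-chow}
Let $X$ be a tower over $K$. Then $X_L$ is $R$-trivial for every algebraic extension $L/K$, and the degree map $\mathrm{CH}_0(X)\to\ZZ$ is an isomorphism.
\end{cor}

\begin{cor} \label{cor-padic}
Let $X$ be a tower over a finite extension $F$ of $\QQ_p$. There is a finite unramified extension of $F$ over which all points of $X(F)$ become $R$-equivalent.
\end{cor}

\begin{rmk}
We do not settle the question for all rationally connected varieties over $K$. For instance, the method does not apply to del Pezzo surfaces of degree at most $3$ and Picard rank one.
\end{rmk}


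\section{Power series with prescribed fibers} \label{sec-local}

\mni
In this section $K$ is complete.

\begin{prop} \label{prop-local}
Let $M/K$ be a finite Galois extension, and let $S$ be a finite set of elements $s\in\Kb$ with $0<|s|<1$. There exists $\psi\in u\OO[[u]]$, nonzero modulo $\pi$, such that $M\subset K(a)$ for every $a\in\Kb$ with $|a|<1$ and $\psi(a)\in S$.
\end{prop}

\mni
For $p>0$ the proof uses tilting, which we recall. The ring $\OO$ is finite over the ring $W(k)$ of Witt vectors. Denote by $C$ the completion of $\Kb$. The tilt $C^\flat$ is a complete, algebraically closed field of characteristic $p$. Its valuation ring $\OO_{C^\flat}$ is the set of sequences $y=(y^{(n)})_{n\geq0}$ in $\OO_C$ with $(y^{(n+1)})^p=y^{(n)}$. One writes $y^\sharp=y^{(0)}$ and $|y|=|y^\sharp|$. The field $k$ embeds in $C^\flat$ by $c\mapsto([c^{1/p^n}])_n$. The group $\Gamma$ acts on $C^\flat$ by $k$-linear isometries commuting with $\sharp$.

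For each $n$, the map $y\mapsto y^{(n)}$ induces a ring homomorphism $\OO_{C^\flat}\to\OO_C/p$. Hence
\begin{equation} \label{eq-tilt}
|y-y'|\leq|p|^{p^n}
\iff y^{(n)}\equiv y'^{(n)} \bmod p
\implies y^\sharp\equiv y'^\sharp \bmod p^{n+1}.
\end{equation}
There is a homomorphism of $W(k)$-algebras
$$
\vartheta:W(\OO_{C^\flat})\to\OO_C,\qquad \sum_j p^j[y_j]\mapsto\sum_j p^jy_j^\sharp.
$$

\begin{thm}\cite[\S2.2 and Th\'eor\`eme 2.4.1]{FF} \label{thm-FF}
Let $D$ be an algebraically closed field of characteristic $p$, complete for a nontrivial absolute value. Let $\xi=\sum p^j[y_j]\in W(\OO_D)$ be primitive, i.e., $y_0\neq0$ and some $y_j$ is a unit. Then $\xi$ is a unit times a finite product of elements $p-[z]$ with $0<|z|<1$. For each such $z$, the ring $W(\OO_D)/(p-[z])$ is the valuation ring of a complete, algebraically closed, rank one valued field of characteristic $0$.
\end{thm}

\begin{lem} \label{lem-dense}
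Let $\sigma\in C^\flat$ satisfy $0<|\sigma|<1$ and $\sigma^\sharp\in\Kb$. For every $\alpha\in\OO_{\Kb}$ and every $J\geq1$, there exist $y_0,\dots,y_{J-1}\in\OO_{C^\flat}$, integral over $k[[\sigma]]$, such that
$$
\alpha\equiv\sum_{j<J}p^jy_j^\sharp \mod p^J.
$$
\end{lem}

\begin{proof}
Denote by $D$ the closure in $C^\flat$ of the algebraic closure of $k((\sigma))$. It is complete and algebraically closed, with residue field $k$. Let $\mu$ be the minimal polynomial of $\sigma^\sharp$ over $W(k)[1/p]$. Its coefficients, other than the leading one, lie in $pW(k)$. The element $\xi=\mu([\sigma])$ of $W(\OO_D)$ reduces modulo $p$ to $\sigma^{\deg\mu}\neq0$. Its image in $W(k)$ is $\mu(0)\neq0$. Thus $\xi$ is primitive.

Since $\vartheta(\xi)=0$ and $\OO_C$ is a domain, $\vartheta$ kills one of the factors $p-[z]$ in Theorem~\ref{thm-FF}. The kernel of the induced map
$$
W(\OO_D)/(p-[z])\to\OO_C
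$$
is a prime ideal not containing $p$, hence is zero. So $\vartheta(W(\OO_D))$ is an integrally closed subring of $\OO_C$ which contains $W(k)$ and has algebraically closed fraction field. It therefore contains $\alpha$. Write $\alpha=\sum p^jy_j^\sharp$ with $y_j\in\OO_D$, and discard the terms with $j\geq J$. By \eqref{eq-tilt}, each remaining $y_j$ may be replaced by a sufficiently close element of $\OO_D$ which is algebraic over $k((\sigma))$. Such an element is integral over $k[[\sigma]]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
Enlarge $S$ so that it is stable under $\Gamma$. Choose an integer $r\geq1$ such that every $s\in S$ satisfies $|s|=|\pi|^{r/r_s}$ for an integer $r_s\geq1$. Then
\begin{equation} \label{eq-ram}
a^N\in S\implies N \text{ divides } r\,[K(a):K].
\end{equation}
If $p=0$, then $K$ has a unique extension of each degree, and $\psi=u^{r[M:K]}$ has the required property. So assume that $p>0$.

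Choose $\alpha\in\OO_M$ with $M=K(\alpha)$. Choose $J\geq1$ such that $|p|^J$ is less than the distance between any two distinct conjugates of $\alpha$. Denote by $\Sigma$ the set of $\sigma\in\OO_{C^\flat}$ with $\sigma^\sharp\in S$.

\begin{claim} \label{claim-orbits}
The group $\Gamma$ has finitely many orbits on $\Sigma$.
\end{claim}

\mni
The set of $p^n$-th roots of elements of $S$ has $p^n\cdot\#S$ elements. By \eqref{eq-ram}, each orbit in it has at least $p^n/r$ elements. So it has at most $r\cdot\#S$ orbits. Since $\Gamma$ is compact, two elements of $\Sigma$ in distinct orbits have $n$-th components in distinct orbits for all large $n$. Thus $\Sigma$ also has at most $r\cdot\#S$ orbits, proving Claim~\ref{claim-orbits}.

\begin{claim} \label{claim-f}
There is a nonzero series $f\in xk[[x]]$ with the following property. For every $x_0\in C^\flat$ with $|x_0|<1$ and $f(x_0)\in\Sigma$, there exist $b_0,\dots,b_{J-1}\in k[[x]]$ and a conjugate $\alpha'$ of $\alpha$ such that
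$$
\alpha'\equiv\sum_{j<J}p^j\,b_j(x_0)^\sharp \mod p^J.
$$
\end{claim}

\mni
Choose representatives $\sigma_i$ of the orbits in $\Sigma$. Apply Lemma~\ref{lem-dense} to $\sigma_i$ and $\alpha$ to obtain elements $y_{ij}$. Choose monic polynomials $h_{ij}(t,Y)\in k[[t]][Y]$ with $h_{ij}(\sigma_i,y_{ij})=0$. A common splitting field of these finitely many polynomials over $k((t))$ is complete and discretely valued, with residue field $k$. So it has the form $k((x))$, with $t=f(x)\in xk[[x]]$. Every $h_{ij}(f(x),Y)$ is a product of factors $Y-b(x)$ with $b\in k[[x]]$.

Suppose that $f(x_0)=\gamma\sigma_i$ with $\gamma\in\Gamma$. Then $\gamma y_{ij}$ is a root of $h_{ij}(f(x_0),Y)$, so it equals $b_j(x_0)$ for some $b_j\in k[[x]]$. Applying $\gamma$ to the congruence of Lemma~\ref{lem-dense} gives Claim~\ref{claim-f}, with $\alpha'=\gamma\alpha$.

\mni
Let $e$ be the order of vanishing of $f$. Fix $n$ with $p^n\geq ep^{J-1}$; in particular $n+1\geq J$. For $b=\sum c_ix^i$ in $k[[x]]$, put
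$$
\widetilde b(u)=\sum_i[c_i^{1/p^n}]\,u^i\in W(k)[[u]].
$$
For $y\in C^\flat$ with $|y|<1$ we have $b(y)^{(n)}\equiv\widetilde b(y^{(n)})$ modulo $p$, and so
\begin{equation} \label{eq-lift}
b(y)^\sharp\equiv\widetilde b(y^{(n)})^{p^n}\mod p^{n+1}.
\end{equation}
Define $\psi=\widetilde f^{\,p^n}$. This lies in $u\OO[[u]]$ and is nonzero modulo $\pi$.

Let $a\in\Kb$ satisfy $|a|<1$ and $\psi(a)\in S$. Choose $y,\sigma\in\OO_{C^\flat}$ with $y^{(n)}=a$ and $\sigma^{(n)}=\widetilde f(a)$. Then $\sigma^\sharp=\psi(a)$, so $\sigma\in\Sigma$. Also $f(y)^{(n)}\equiv\sigma^{(n)}$ modulo $p$, so $|f(y)-\sigma|\leq|p|^{p^n}$. By Weierstrass preparation, $f(x)-\sigma$ is a unit times a monic polynomial of degree $e$ with all roots in the open unit disc. One of these roots, say $x_0$, therefore satisfies
$$
|y-x_0|\leq|p|^{p^n/e}\leq|p|^{p^{J-1}}.
$$
Take $b_j$ and $\alpha'$ as in Claim~\ref{claim-f}. Since $|b_j(y)-b_j(x_0)|\leq|y-x_0|$, the congruences \eqref{eq-tilt} and \eqref{eq-lift} give
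$$
\alpha'\equiv\sum_{j<J}p^j\,b_j(y)^\sharp\equiv\sum_{j<J}p^j\,\widetilde b_j(a)^{p^n}\mod p^J.
$$
The right side lies in the complete field $K(a)$. By Krasner's lemma and the choice of $J$, the field $K(a)$ contains $K(\alpha')=M$.
\end{proof}


\section{Attaching teeth} \label{sec-teeth}

\begin{lem} \label{lem-pencil}
Let $\Theta$ and $M$ be as in Proposition~\ref{prop-cover}. There exist $A,B\in K[u]$, with $A$ monic, $\deg A>\deg B$, $A(0)=0$ and $B(0)\neq0$, such that $M\subset K(a)$ for every $\theta\in\Theta$ and every root $a$ of $A-\theta B$.
\end{lem}

\begin{proof}
First assume that $K$ is complete. The extension $M/K$ is totally ramified, say of degree $m$. Let $g\in\OO[u]$ be the minimal polynomial of a uniformizer of $M$, so that $g\equiv u^m$ modulo $\pi$. By Krasner's lemma there exists $\delta\in(0,1)$ such that, for $b\in\Kb$,
\begin{equation} \label{eq-delta}
|g(b)|<\delta\implies M\subset K(b).
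\end{equation}
Choose $c\in K^\times$ such that every element of $S=c\Theta$ has absolute value less than $\delta$. Let $\psi$ be as in Proposition~\ref{prop-local}. Write $\psi=PU$, where $U\in\OO[[u]]^\times$ and $P$ is a monic polynomial of degree $d\geq1$ with $P\equiv u^d$ modulo $\pi$. Note that $P(0)=0$.

There exists $\epsilon>0$ such that, for $s\in S$ and $a\in\Kb$ with $|a|<1$,
\begin{equation} \label{eq-eps}
|\psi(a)-s|<\epsilon\implies M\subset K(a).
\end{equation}
Indeed, by Weierstrass preparation over $K(s)$, we have $|\psi(a)-s|=\prod_{i=1}^d|a-a_i|$, where $a_i\in\Kb$, $|a_i|<1$ and $\psi(a_i)=s$. If this product is small enough, Krasner's lemma gives $K(a_i)\subset K(a)$ for some $i$, and $K(a_i)$ contains $M$.

Since all roots of $P$ lie in the open unit disc, there exists $\rho<1$ such that $|a|\leq\rho$ whenever $|P(a)|<\delta$. Choose $N\geq1$ with $\rho^N<\epsilon$. Choose units $c_1,\dots,c_N\in\OO$ with distinct residues, and put
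$$
T(u)=\prod_{j=1}^N g(u-c_j).
$$
The roots of $T$ are the points at which the teeth are attached. The series $T/U$ is a unit of $\OO[[u]]$. Let $Q\in\OO[u]$ be its truncation of degree less than $N$, so that $Q(0)$ is a unit and
$$
T/Q\equiv U\mod u^N\OO[[u]].
$$
Define $A=PT$ and $B=cQ$. These satisfy the conditions on degrees and on values at $0$. A root $a$ of $A-\theta B$ satisfies
$$
P(a)\,T(a)=s\,Q(a),\qquad s=c\theta\in S.
$$
There are three cases.

If $|a|>1$, the left side has absolute value $|a|^{d+mN}$, which exceeds that of the right side. So this case does not occur.

If $|a|=1$, then $|P(a)|=1$, and so $|T(a)|\leq|s|<\delta$. Since the $c_j$ have distinct residues, at most one factor $g(a-c_j)$ is a nonunit. That factor has absolute value less than $\delta$. By \eqref{eq-delta}, $M\subset K(a)$.

If $|a|<1$, then $T(a)$ and $Q(a)$ are units. So $|P(a)|=|s|<\delta$, and $|a|\leq\rho$. Hence
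$$
|\psi(a)-s|=|P(a)|\cdot|U(a)-T(a)/Q(a)|\leq\rho^N<\epsilon.
$$
By \eqref{eq-eps}, $M\subset K(a)$. This proves the lemma for complete $K$.

\mni
In general, let $A,B$ be polynomials as above for the completion $\widehat K$ and the extension $M\widehat K$. Approximate them by polynomials $A',B'\in K[u]$ of the same degrees, with $A'$ monic, $A'(0)=0$ and $B'(0)\neq0$. Every root $a'$ of the monic polynomial $A'-\theta B'$ is close to a root $a$ of $A-\theta B$. For a close enough approximation, Krasner's lemma gives $M\subset\widehat K(a)\subset\widehat K(a')$. The Henselian field $K(a')$ has characteristic $0$, so it is algebraically closed in its completion $\widehat K(a')$. Thus $M\subset K(a')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-cover}]
Take $\phi=A/B$, with $A$ and $B$ as in Lemma~\ref{lem-pencil}.
\end{proof}

\subsection{Pulling back torsors} \label{ssec-pull}

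Call a morphism $\phi:\PP^1_K\to\PP^1_K$ \emph{pointed} if it fixes $0$ and $\infty$. A pointed morphism maps $\SP\Lambda$ to itself, and pullback by it does not change the fibers of a torsor at $0$ and $\infty$.

The fields $K$ and $\Kb(u)$ are $C_1$ of characteristic $0$, so they have cohomological dimension at most $1$. Over such a field, every torsor under a connected linear group is trivial (Steinberg), and every homogeneous space of such a group has a rational point (Springer), cf.\ \cite[III.2.3, III.2.4]{Serre}.

By the theorem of Raghunathan and Ramanathan \cite{RR}, in characteristic $0$ every torsor over the affine line under a connected reductive group is pulled back from the base field. Torsors under unipotent $K$-groups over affine $K$-schemes are trivial. Together with Steinberg's theorem, these facts show that every torsor over $\mathbb{A}^1_K$ under a connected linear $K$-group is trivial.

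\begin{cor} \label{cor-kill}
Let $\beta$ be either a torsor over $\Lambda$ under a connected linear $K$-group $G$, or an element of $H^2_{\textup{\'et}}(\Lambda,Z)$ for a finite commutative $K$-group $Z$. There is a pointed morphism $\phi$ such that $\phi^*\beta$ is trivial over $\Lambda$.
\end{cor}

\begin{proof}
Extend $\beta$ to an open subset $\PP^1_K-\Theta$ containing $0$ and $\infty$. It is trivial over the function field of $\PP^1_{\Kb}$, hence over the function field of $\PP^1_M$ for some finite Galois extension $M/K$. Let $\phi$ be as in Proposition~\ref{prop-cover}.

Let $a$ be a closed point of $\phi^{-1}(\Theta)$, and let $F_a$ be the fraction field of the Henselian local ring at $a$. The residue field of $a$ contains $M$, so $F_a$ contains $M$ by Hensel's lemma. Thus $\phi^*\beta$ is trivial over $F_a$. It follows that $\phi^*\beta$ extends to all of $\PP^1_K$. For a torsor, glue it to the trivial torsor on a Nisnevich neighborhood of each $a$. For a class in $H^2$, use the localization sequence, whose boundary map at $a$ factors through $H^2(F_a,Z)$ by excision.

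Now restrict the extension to $\PP^1_K-\{1\}\cong\mathbb{A}^1_K$, which contains $\SP\Lambda$. Every $G$-torsor there is trivial, and $H^2_{\textup{\'et}}(\mathbb{A}^1_K,Z)=H^2(K,Z)=0$.
\end{proof}

\mni
The next lemma is well known, cf.\ \cite{CTSa}.

\begin{lem} \label{lem-ab}
Any two $K$-points of a $K$-torus are linked. For a finite commutative $K$-group $Z$, any two elements of $H^1(K,Z)$ are linked.
\end{lem}

\begin{proof}
Let $T$ be a torus. A surjection from a permutation module onto its cocharacter module gives a surjection $T'\to T$ whose kernel is a torus, where $T'=R_{L/K}\mathbb{G}_m$ for an \'etale algebra $L$. By Steinberg's theorem, $T'(K)\to T(K)$ is surjective. Any two elements $z_0,z_1\in L^\times$ are linked by the unit $(z_0+z_1u)/(1+u)$ of $L\otimes_K\Lambda$. This proves the first assertion.

For the second, embed $Z$ in a torus $T$. Since $H^1(K,T)=0$, every $Z$-torsor over $K$ is the fiber of $T\to T/Z$ over a $K$-point. Apply the first assertion to $T/Z$.
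\end{proof}

\begin{prop} \label{prop-nilp}
Let $Q$ be a finite $K$-group with $Q(\Kb)$ nilpotent. Any two elements $\xi_0,\xi_\infty$ of $H^1(K,Q)$ are linked.
\end{prop}

\begin{proof}
Use induction on the order, the trivial group being clear. Let $Z$ be the center of $Q$. By the induction hypothesis, the images of $\xi_0$ and $\xi_\infty$ are linked by a $Q/Z$-torsor over $\Lambda$. The obstruction to lifting it to a $Q$-torsor lies in $H^2_{\textup{\'et}}(\Lambda,Z)$ and is compatible with pullback. By Corollary~\ref{cor-kill}, after a pointed pullback there is a lift $E$.

The group $H^1(K,Z)$ acts transitively on each nonempty fiber of the map $H^1(K,Q)\to H^1(K,Q/Z)$, cf.\ \cite[I.5.7]{Serre}. So $\xi_0=\zeta_0\cdot[E_0]$ and $\xi_\infty=\zeta_\infty\cdot[E_\infty]$ for some $\zeta_0,\zeta_\infty\in H^1(K,Z)$. By Lemma~\ref{lem-ab}, these are linked by a $Z$-torsor $\zeta$ over $\Lambda$. The contracted product $\zeta\cdot E$ links $\xi_0$ and $\xi_\infty$.
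\end{proof}


\section{Sections of group extensions} \label{sec-groups}

\mni
This section reduces arbitrary finite groups to groups of prime power order. It uses two properties of $\Gamma$. First, since $\Gamma$ has cohomological dimension at most $1$, it is \emph{projective}: continuous homomorphisms from $\Gamma$ lift along surjections of profinite groups, cf.\ \cite[I.5.9]{Serre}. Second, the wild inertia group $\Gamma_1$ is a normal pro-$p$ subgroup, trivial if $p=0$, and
$$
\Delta=\Gamma/\Gamma_1\cong\prod_{\ell\neq p}\ZZ_\ell.
$$
The group $\Delta$ is also projective. Consider an extension of profinite groups
$$
1\to F\to\Pi\to\Gamma\to1
$$
with $F$ finite. A \emph{section} is a continuous homomorphism $s:\Gamma\to\Pi$ splitting it.

\begin{defn} \label{defn-move}
Two sections $s,s'$ differ by a \emph{move} if there is a subgroup $Q\subset F$ of prime power order, normalized by $s(\Gamma)$, such that $s'(\gamma)\in Q\,s(\gamma)$ for all $\gamma$. Denote by $\approx$ the equivalence relation generated by moves and by conjugation under $F$. The same definition applies to extensions of $\Delta$ or of $\widehat\ZZ$.
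\end{defn}

\begin{prop} \label{prop-sections}
Any two sections of $\Pi\to\Gamma$ are equivalent under $\approx$.
\end{prop}

\mni
The procyclic case is proved by the counting argument used for divisibility theorems of Frobenius--Solomon type, cf.\ \cite{KM}.

\begin{lem} \label{lem-count}
Let $C$ be a finite group with a continuous action of $\widehat\ZZ$, resp.\ of $\Delta$. Any two sections of $C\rtimes\widehat\ZZ$, resp.\ of $C\rtimes\Delta$, are equivalent under $\approx$.
\end{lem}

\begin{proof}
The group $\Delta$ is a direct factor of $\widehat\ZZ$. If $\widehat\ZZ$ acts through $\Delta$, then restriction to $\Delta$ is surjective on sections and preserves $\approx$. So it suffices to treat $\widehat\ZZ$. Identify a section with its value at $1$, which is an arbitrary element of the fiber $\mathcal{T}$ of $C\rtimes\widehat\ZZ$ over $1$. Let $\mathcal{E}\subset\mathcal{T}$ be an equivalence class. Since $\#\mathcal{T}=\#C$, it suffices to prove that $\#S$ divides $\#\mathcal{E}$ for every Sylow subgroup $S$ of $C$.

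For $x\in\mathcal{T}$, let $S_x$ be the largest subgroup of $S$ normalized by $x$, and call the coset $S_xx$ a \emph{block}. If $x'\in S_xx$, then $x'$ normalizes $S_x$, so $S_x\subset S_{x'}$. Then $x\in S_{x'}x'$, so by symmetry $S_x=S_{x'}$. Thus the blocks partition $\mathcal{T}$. Elements of one block differ by moves, and $S$ permutes the blocks by conjugation. Hence $\mathcal{E}$ is a union of $S$-orbits of blocks.

Let $S'\subset S$ be the stabilizer of the block $S_xx$. It contains $S_x$. For $g\in S'$ we have $gxg^{-1}\in S_xx$, and so
$$
xg^{-1}x^{-1}\in g^{-1}S_x\subset S'.
$$
Thus $x$ normalizes $S'$, which forces $S'=S_x$. The orbit of the block therefore consists of $[S:S_x]$ blocks, each of size $\#S_x$. So every orbit covers exactly $\#S$ elements of $\mathcal{T}$.
\end{proof}

\begin{lem} \label{lem-normal}
Let $Q\subset F$ be a subgroup of prime power order which is normal in $\Pi$. If all sections of $\Pi/Q$ are equivalent, then so are all sections of $\Pi$.
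\end{lem}

\begin{proof}
By projectivity, every section of $\Pi/Q$ lifts to $\Pi$. Any two lifts differ by a move, and conjugate sections have conjugate lifts. It remains to show that two sections $\overline s,\overline s'$ of $\Pi/Q$ which differ by a move have equivalent lifts.

Let $\overline L\subset F/Q$ be the $\ell$-group defining the move. Let $N\subset\Pi'$ be the inverse images in $\Pi$ of $\overline L\subset\overline L\,\overline s(\Gamma)$. Let $L$ be a Sylow $\ell$-subgroup of $N$, so that $N=QL$. By the Frattini argument,
$$
\Pi'=N\cdot N_{\Pi'}(L)=Q\cdot N_{\Pi'}(L).
$$
So $\overline s$ lifts to a section $t$ whose image normalizes $L$. The group $L\,t(\Gamma)$ surjects onto $\Pi'/Q$, which contains $\overline s'(\Gamma)$. So $\overline s'$ lifts to a section $t'$ with values in $L\,t(\Gamma)$. The sections $t$ and $t'$ differ by a move.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-sections}]
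Use induction on $\#F$, the case $F=1$ being clear. Say that a section \emph{normalizes} a subgroup if its image does.

\begin{claim} \label{claim-norm}
Two sections which normalize the same nontrivial subgroup $Q\subset F$ of prime power order are equivalent.
\end{claim}

\mni
They are sections of $N_\Pi(Q)$, which is an extension of $\Gamma$ by $N_F(Q)$. The induction hypothesis applies to $N_\Pi(Q)/Q$. So Claim~\ref{claim-norm} follows from Lemma~\ref{lem-normal}.

\begin{claim} \label{claim-tame}
Two sections $s,s'$ which agree on $\Gamma_1$ are equivalent.
\end{claim}

\mni
Let $C$ be the centralizer of $s(\Gamma_1)$ in $F$. Conjugation through $s$ gives an action of $\Delta$ on $C$. For every $\gamma$, the elements $s(\gamma)$ and $s'(\gamma)$ induce the same automorphism of $s(\Gamma_1)$. So $\gamma\mapsto s'(\gamma)s(\gamma)^{-1}$ is a cocycle with values in $C$, and it factors through $\Delta$. This identifies the sections agreeing with $s$ on $\Gamma_1$ with the sections of $C\rtimes\Delta$. Moves and conjugations of the latter give moves and conjugations of the former. So Claim~\ref{claim-tame} follows from Lemma~\ref{lem-count}.

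\mni
If $p=0$, this finishes the proof. Suppose that $p>0$ does not divide $\#F$. For any two sections, $s(\Gamma_1)$ and $s'(\Gamma_1)$ are Sylow pro-$p$ subgroups of $F\,s(\Gamma_1)$, so they are conjugate under $F$. After this conjugation the sections agree on $\Gamma_1$, and Claim~\ref{claim-tame} applies.

Finally suppose that $p$ divides $\#F$. Let $s$ be a section, and let $C$ be the centralizer of $s(\Gamma_1)$ in $F$. Since $\Gamma_1$ is pro-$p$, we have $\#C\equiv\#F\equiv0$ modulo $p$. By the Frattini argument, the normalizer in $C\rtimes\Delta$ of a Sylow $p$-subgroup of $C$ surjects onto $\Delta$, hence admits a section. By Claim~\ref{claim-tame}, $s$ is therefore equivalent to a section $s'$ normalizing a nontrivial $p$-subgroup $Q$ of $F$.

Choose such a pair $(s',Q)$ with $\#Q$ maximal. Let $Q'\supset Q$ be a Sylow $p$-subgroup of $N_F(Q)$. By the Frattini argument, $N_\Pi(Q)\cap N_\Pi(Q')$ surjects onto $\Gamma$, hence admits a section $s''$. By Claim~\ref{claim-norm}, $s''\approx s'$. Maximality gives $Q'=Q$, so $Q$ is a Sylow $p$-subgroup of $F$. As these subgroups are conjugate, every section is equivalent to one normalizing a fixed Sylow $p$-subgroup. A last application of Claim~\ref{claim-norm} completes the proof.
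\end{proof}


\section{Proofs of the main theorems} \label{sec-proofs}

\mni
A Henselian field is \emph{large}: on a smooth, irreducible $K$-scheme of finite type with a $K$-point, the $K$-points are Zariski dense. We use the following theorem of Koll\'ar to pass between birational models.

\begin{thm}\cite[Theorem 1.4]{Kol99}, \cite[Theorem 23]{Kol04} \label{thm-Kollar}
Let $X$ be a smooth, projective, rationally connected variety over a large field $K$ of characteristic $0$. Every nonempty finite set of mutually $R$-equivalent $K$-points is contained in $f(\PP^1(K))$ for a $K$-morphism $f:\PP^1\to X$ with $f^*T_X$ ample.
\end{thm}

\begin{lem} \label{lem-bir}
Let $X$ be a smooth, projective, rationally connected $K$-variety which is birational to a smooth, $R$-trivial variety $V$. Then $X$ is $R$-trivial.
\end{lem}

\begin{proof}
Every $x\in X(K)$ is linked to a point of any given dense open subset. Indeed, by Theorem~\ref{thm-Kollar} there exists $f:\PP^1\to X$ with $f(0)=x$ and $f^*T_X$ ample. The scheme of morphisms sending $0$ to $x$ is smooth at $f$, and so is its evaluation map at $\infty$. As $K$ is large, the values at $\infty$ of its $K$-points are dense in $X$.

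The same holds for a smooth, projective compactification $X'$ of $V$. Hence $X'$ is $R$-trivial. Let $U$ be a common dense open subset of $X$ and $X'$. It has a $K$-point. By Theorem~\ref{thm-Kollar}, any two of its $K$-points are linked in $X'$, and thus in $U$. By the first paragraph, $X$ is $R$-trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hom}]
\textbf{(i)} First let $H$ be finite. Put $F=H(\Kb)$ and $\Pi=F\rtimes\Gamma$. Then $H^1(K,H)$ is the set of sections of $\Pi$ up to conjugation by $F$. By Proposition~\ref{prop-sections}, it suffices to link the classes of two sections $s,s'$ differing by a move.

Let $Q$ be the subgroup defining the move. Conjugation through $s$ defines the twisted form $H_s$ of $H$, and it makes $Q$ a $K$-subgroup of $H_s$. The map $\gamma\mapsto s'(\gamma)s(\gamma)^{-1}$ is a cocycle with values in this subgroup. By Proposition~\ref{prop-nilp}, its class is linked to the trivial class in $H^1(K,Q)$, hence in $H^1(K,H_s)$. Twisting identifies $H_s$-torsors with $H$-torsors over every $K$-scheme, compatibly with pullback. It sends the two classes just linked to those of $s'$ and $s$. This proves (i) for finite groups.

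\mni
For general $H$, there is a finite $K$-subgroup $H'\subset H$ which surjects onto the component group $H/H^0$, by \cite[Lemme 5.11]{BS} or \cite[Theorem 1.1]{Brion}. Consider the maps
$$
H^1(K,H')\to H^1(K,H)\to H^1(K,H/H^0).
$$
The composition is surjective since $\Gamma$ is projective. The second map is injective, by Steinberg's theorem for the twisted forms of $H^0$. So the first map is surjective, and (i) follows from the finite case.

\mni
\textbf{(ii)} Let $G$ be the connected group acting on $V$. By Springer's theorem $V$ has a $K$-point, so $V=G/H$ for a $K$-subgroup $H$. Sending a point to the fiber of $G\to V$ over it induces a bijection
$$
G(K)\backslash V(K)\to H^1(K,H),
$$
because $H^1(K,G)$ is trivial.

Each $G(K)$-orbit lies in one $R$-equivalence class. Indeed, by the Jordan decomposition $G(K)$ is generated by semisimple and unipotent elements. A semisimple element lies in a $K$-torus, and a nontrivial unipotent element lies in a copy of $\mathbb{G}_a$. Both are linked to the identity, the first by Lemma~\ref{lem-ab}.

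Next, let $E$ be an $H$-torsor over $\Lambda$. By Corollary~\ref{cor-kill}, after a pointed pullback the induced $G$-torsor is trivial. Then $E$ is the pullback of $G\to V$ by an element of $V(\Lambda)$. So the orbits corresponding to linked elements of $H^1(K,H)$ contain linked points. By (i), $V$ is $R$-trivial. Since $V$ is unirational, the last assertion follows from Lemma~\ref{lem-bir}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fib}]
The base and the geometric generic fiber are rationally connected, so $X$ is rationally connected by \cite{GHS}. By Lemma~\ref{lem-bir}, it suffices to find one smooth, $R$-trivial model.

In case (a), spread out the torsor to a $G$-torsor $E$ over a dense open subset $Y^\circ\subset Y$. Let $V\to Y^\circ$ be the associated fibration with fiber $Z$. The set $Y^\circ(K)$ is nonempty since $K$ is large. By Steinberg's theorem, the fiber of $V$ over each of its points is isomorphic to $Z$. It is $R$-trivial by Theorem~\ref{thm-hom}.

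Let $y_0,y_\infty\in Y^\circ(K)$ be distinct. By Theorem~\ref{thm-Kollar} they are linked by some $h\in Y(\Lambda)$, which necessarily lies in $Y^\circ(\Lambda)$. By Corollary~\ref{cor-kill}, after composing $h$ with a pointed morphism, $h^*E$ is trivial. Then $h^*V\cong Z\times_K\SP\Lambda$. A constant section links a $K$-point of $V$ over $y_0$ to a $K$-point over $y_\infty$. Thus $V$ is $R$-trivial. Conics are the case $G=\mathrm{PGL}_2$, $Z=\PP^1$.

In case (b), the generic quadric contains a smooth conic over $K(Y)$, namely a general plane section. Spread these out to smooth fibrations $V'\subset V$ over a dense open subset $Y^\circ$. By case (a), $V'$ is $R$-trivial. The fiber of $V$ over a $K$-point is a homogeneous space of a special orthogonal group, so it is $R$-trivial. It contains a $K$-point of $V'$ because $K$ is $C_1$. Hence $V$ is $R$-trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-chow}]
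Every finite extension $L$ of $K$ satisfies the hypotheses on $K$, and $X_L$ is a tower. So $X_L$ is $R$-trivial by repeated use of Theorem~\ref{thm-fib}. The case of an infinite algebraic extension follows, since any two points are defined over a finite subextension.

Fix $x_0\in X(K)$. A closed point $x$ with residue field $L$ defines an $L$-point which is $R$-equivalent, hence rationally equivalent, to $x_0$ on $X_L$. Pushing forward gives $[x]=[L:K]\,[x_0]$ in $\mathrm{CH}_0(X)$. Thus $[x_0]$ generates this group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-padic}]
By \cite{Kol99}, the set $X(F)/R$ is finite. By Theorem~\ref{thm-fib}, representatives of its classes are $R$-equivalent over the maximal unramified extension of $F$. The finitely many rational curves involved are defined over a finite subextension.
\end{proof}


\begin{thebibliography}{KMM92}

\bibitem[BS64]{BS}
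A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964), 111--164.

\bibitem[Bou24]{Bou}
E.~Boughattas, \emph{Unirationality and $R$-equivalence for conic bundles over quasi-finite fields}, arXiv:2410.19686.

\bibitem[Bri15]{Brion}
M.~Brion, \emph{On extensions of algebraic groups with finite quotient}, Pacific J. Math. \textbf{279} (2015), 135--153.

\bibitem[CT83]{CT83}
J.-L.~Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983), 1--20.

\bibitem[CT11]{CT11}
J.-L.~Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in Arithmetic geometry, Lecture Notes in Math. \textbf{2009}, Springer, 2011, 1--44.

\bibitem[CTS77]{CTSa}
J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 175--229.

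\bibitem[CTS87]{CTSk}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{$R$-equivalence on conic bundles of degree $4$}, Duke Math. J. \textbf{54} (1987), 671--677.

\bibitem[FF18]{FF}
L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[Gil01]{Gille}
P.~Gille, \emph{$R$-\'equivalence sur les $G$-rev\^etements sur les corps locaux non archim\'ediens}, J. Number Theory \textbf{91} (2001), 284--292.

\bibitem[GHS03]{GHS}
T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[KM17]{KM}
A.~A.~Klyachko and A.~A.~Mkrtchyan, \emph{Strange divisibility in groups and rings}, Arch. Math. \textbf{108} (2017), 441--451.

\bibitem[Kol99]{Kol99}
J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. (2) \textbf{150} (1999), 357--367.

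\bibitem[Kol04]{Kol04}
J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem[MB03]{MB}
L.~Moret-Bailly, \emph{Sur la $R$-\'equivalence de torseurs sous un groupe fini}, J. Number Theory \textbf{99} (2003), 383--404.

\bibitem[RR84]{RR}
M.~S.~Raghunathan and A.~Ramanathan, \emph{Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. \textbf{93} (1984), 137--145.

\bibitem[RS09]{RS}
M.~Roth and J.~Starr, \emph{A local-global principle for weak approximation on varieties over function fields}, arXiv preprint, 2009.

\bibitem[Ser97]{Serre}
J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[UT26]{UT}
\emph{Stably irrational universal torsors over geometrically rational surfaces}, preprint, arXiv:2612.51127.

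\bibitem[Yan85]{Yan}
V.~I.~Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles and splitting fields of simple central algebras}, Dokl. Akad. Nauk BSSR \textbf{29} (1985), 1061--1064.

\end{thebibliography}

\end{document}
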